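# Strong well-posedness for SDEs with critical singular drifts driven by multiplicative fractional noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B^H$ be a fractional Brownian motion with $H\in(0,1/2)$, and let $\sigma\in C_b^\infty$ be uniformly elliptic. We show that
$$dX_t=b(t,X_t)\,dt+\sigma(X_t)\,dB^H_t,\qquad X_0=x_0\in\mathbb R^d,$$
has a pathwise unique strong solution whenever $b\in L^q_tL^p_x$, $2\le p,q<\infty$ and $\frac1q+\frac{Hd}p\le1-H$. The critical line is included, and exponents below $2$ are allowed under one further inequality. The noise may be lifted to a rough path in any adapted way that uses finitely many Wiener chaoses, so no lower bound on $H$ is needed. For $d\ge2$, strong existence can fail at every pair of exponents beyond the critical line. The proof combines a finite-dimensional integration by parts, a density bound at critical scaling, and a logarithmic stability estimate.

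## 1. Introduction

This paper concerns the equation
$$dX_t=b(t,X_t)\,dt+\sigma(X_t)\,dB^H_t,\qquad X_0=x_0\in\mathbb R^d,\quad t\in[0,1].\tag{1.1}$$
Here $B^H$ is a $d_1$-dimensional fractional Brownian motion (fBm) with $H<1/2$. The coefficient $\sigma\in C_b^\infty(\mathbb R^d;\mathbb R^{d\times d_1})$ satisfies $\sigma\sigma^T\ge\lambda_0I_d$ for some $\lambda_0>0$. The drift belongs to $L^q_tL^p_x:=L^q([0,1];L^p(\mathbb R^d;\mathbb R^d))$. Other time horizons follow by scaling.

We assume the Ladyzhenskaya–Prodi–Serrin (LPS) condition, with equality allowed,
$$\kappa:=1-H-\frac1q-\frac{Hd}p\ge0,\tag{H1}$$
together with
$$Hd\Big(\frac1p-\frac12\Big)<\frac12-H.\tag{H2}$$
Condition (H2) is automatic for $p\ge2$. For finite $q$ it also follows from (H1) if $p\ge(1-H)^{-1}$, and hence whenever $Hd\ge1$.

Gu and Yu [15] constructed a strong solution when $\sigma=I_d$, $\kappa>0$ and $2\le p,q<\infty$, and left uniqueness open. Our main purpose is to pass from additive to multiplicative noise. We also obtain uniqueness and reach the critical line.

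For nonconstant $\sigma$, (1.1) is a rough differential equation and depends on a lift of $B^H$. We allow every *admissible* lift in the sense of Definition 1.4. These include the canonical lift for $H>1/4$, and they exist for every $H<1/2$.

### 1.1 Main Result

**Theorem 1.1.** *Let $H\in(0,1/2)$, fix an admissible lift of $B^H$, and let $\sigma$ be as above. Let $p,q\in(1,\infty)$ satisfy (H1) and (H2). Then, for every $b\in L^q_tL^p_x$ and $x_0\in\mathbb R^d$:*

1. *Equation (1.1) has a strong solution $X$.*
2. *Any two solutions on the same filtered space, with the same noise and initial point, are indistinguishable.*
3. *If $b_n\to b$ in $L^q_tL^p_x$ and $x_n\to x_0$, the corresponding solutions converge to $X$ in probability, uniformly on $[0,1]$.*

Condition (H1) cannot be relaxed, even for existence alone.

**Proposition 1.2.** *Let $d\ge2$, $\sigma=I_d$, $p,q\in(1,\infty)$ and $\kappa<0$. There is $b\in L^q_tL^p_x$ for which (1.1) with $x_0=0$ has no strong solution.*

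Thus, for $d\ge2$ and $2\le p,q<\infty$, strong solutions exist for all such $b$, $\sigma$ and $x_0$ **if and only if** $\frac1q+\frac{Hd}p\le1-H$.

**Remark 1.3.** The uniqueness statement is unconditional: no Krylov estimate is assumed for the competing solutions. It concerns adapted solutions, and we do not prove path-by-path uniqueness. We make no claim about the necessity of (H2).

The case $q=\infty$, $\kappa>0$ follows by lowering $q$. The endpoint $q=\infty$, $\kappa=0$ is not covered. For Brownian noise, strong existence can fail there [20].

### 1.2 Motivation and Previous Results

For Brownian noise, Krylov and Röckner [18] proved strong well-posedness under the subcritical LPS condition. Zhang [25] extended this to multiplicative noise, and Röckner and Zhao [23] treated critical drifts. Theorem 1.1 is a fractional counterpart of these results for smooth $\sigma$.

For additive fBm, weak solutions exist on a range larger than (H1), by [4] and [2]. The table lists the closest results on strong solutions for $H<1/2$.

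| Reference | Noise | Drift | Uniqueness |
|---|---|---|---|
| Lê [19] | additive | $\frac1q+\frac{Hd}p<\frac12-H$, $p\ge2$ | pathwise |
| Galeati, Gerencsér [13] | additive | $\frac1{\min(q,2)}+\frac{Hd}p<1-H$ | path-by-path |
| Butkovsky, Lê, Matsuda [3] | additive | $\kappa>0$, $p\ge2Hd$, a stronger form of (H2) | path-by-path |
| Gu, Yu [15] | additive | $\kappa>0$, $p,q\ge2$ | not obtained |
| Catellier, Duboscq [5] | elliptic, $H>\frac14$ | positive Hölder regularity | path-by-path |
| Dareiotis, Gerencsér [8] | elliptic, $H>\frac13$ | positive Hölder regularity | path-by-path |
| Dareiotis, Gerencsér, Lê, Ling [9] | elliptic, $H>\frac13$ | $b(x)\in C^a$, $a>1-\frac1{2H}$ | pathwise |
| Theorem 1.1 | elliptic, all $H<\frac12$ | $\kappa\ge0$ and (H2) | pathwise |

For time-independent $b\in L^p$, the result of [9] applies by embedding when $Hd/p<\frac12-H$. For $p\ge2$, Theorem 1.1 needs only $Hd/p<1-H$. Condition (H2) appears in [3], where it is asked whether it can replace the stronger condition used there.

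*Main contributions and proof strategy.* The arguments of [3] and [15] remove the drift by Girsanov's theorem and then compute with a Gaussian process. Here the driftless solution is not Gaussian, and an admissible lift need not commute with Cameron–Martin translations. We instead conjugate by the driftless flow, as in [22] and [5], and proceed in three steps.

First, we smooth the conjugated drift by integrating by parts in the single Gaussian vector $B^H_t-\mathbb E_sB^H_t$. A smooth truncation of the rough path makes all constants deterministic. A smooth truncation on Wiener space is also used in [15], there for the Girsanov shift.

Second, we bound the density of the flow evaluated along an adapted path of critical size. The bound carries a weight in time that has moments of all orders. The Gaussian approximation follows an idea of Fournier and Printems [11].

Third, we estimate a logarithmic functional of Crippa–De Lellis type [7]. We telescope conditional expectations as in stochastic sewing [19], with the time lag of [14]. As in [3], the decisive gain comes from averaging over the past as well as the future.

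Section 2 contains the preliminaries, and Section 3 states the central estimate. It is proved in Sections 4 and 5, and Theorem 1.1 is deduced in Section 6. Appendix A proves two deterministic lemmas. Appendix B proves Proposition 1.2.

### 1.3 Notation, Conventions and Definitions

- We write $q'$ for the conjugate exponent, $\|\cdot\|_{p,q}$ for the norm of $L^q_tL^p_x$, and $\|\cdot\|_r$ for that of $L^r(\Omega)$.
- Filtrations satisfy the usual conditions, and $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$.
- We set $\ell=\lfloor1/H\rfloor$ and fix $\alpha\in(\frac1{\ell+1},H)$. Then $2\alpha>H$.
- The function $\chi:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$.

We write $B_t=B^H_t=\int_0^tK_H(t,r)\,dW_r$, where $K_H$ is the usual Volterra kernel and $W$ is an $(\mathcal F_t)$-Brownian motion. The processes $B$ and $W$ generate the same filtration. The vector $B_t-\mathbb E_sB_t$ is independent of $\mathcal F_s$, and is centred Gaussian with covariance $\varsigma_{s,t}^2I$. Local nondeterminism (see [4, Appendix B]) gives
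$$c_H(t-s)^H\le\varsigma_{s,t}\le(t-s)^H.\tag{1.2}$$

**Definition 1.4.** An *admissible lift* is a family $\mathbf B=(\mathbf B^w_{s,t})$ of functionals of $W$, indexed by words $w$ in $\{1,\dots,d_1\}$ with $1\le|w|\le\ell$, such that:

- almost surely, $\mathbf B$ is a weakly geometric rough path over $B$, and is $\alpha'$-Hölder for every $\alpha'<H$;
- each $\mathbf B^w_{s,t}$ is $\mathcal F^W_t$-measurable and lies in the sum of the Wiener chaoses of order at most some fixed $n_0$.

The canonical lift for $H>1/4$ has these properties; see [6] and [12, Chapter 15]. For every $H<1/2$, Nualart and Tindel [21] construct such a rough path from multiple Stratonovich integrals of $W|_{[0,t]}$ of order at most $\ell$.

Let $V_i=\sum_j\sigma_{ji}\partial_j$ and $V_w=V_{w_1}\cdots V_{w_{|w|}}$. The Euler map is
$$\mu_{s,t}(x)=x+\sum_{1\le|w|\le\ell}(V_w\,\mathrm{id})(x)\,\mathbf B^w_{s,t}.$$

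**Definition 1.5** (after Davie [10]). A *solution* of (1.1) is a continuous adapted process with $X_0=x_0$ such that, almost surely, $\int_0^1|b(r,X_r)|\,dr<\infty$ and
$$\Big|X_t-\mu_{s,t}(X_s)-\int_s^tb(r,X_r)\,dr\Big|\le\varpi(s,t)^\theta,\qquad s<t,$$
for some $\theta>1$ and some control $\varpi$. A control is a continuous superadditive function vanishing on the diagonal. The solution is *strong* if it is adapted to the completed filtration of $B$.

For $\sigma=I_d$, this is the usual integral equation, whatever the lift.

## 2. Preliminaries

### 2.1 The Driftless Flow

Let $\Phi_{s,t}$ be the flow of (1.1) with $b=0$, and put $\Phi_t=\Phi_{0,t}$. The next two lemmas are proved in Appendix A.

**Lemma 2.1.** *Let $\mathbf x(z)$ be weakly geometric rough paths on a subinterval of $[0,1]$, depending smoothly on $z$ in an open set $U\subset\mathbb R^{d_1}$. Suppose that $|\partial_z^i\mathbf x^w_{s,t}|\le M_i(t-s)^{|w|\alpha}$ for all multi-indices $i$. Then the associated flow consists of diffeomorphisms and is smooth in $(x,z)$. For every $l$, in the norm of $C_b^l(\mathbb R^d\times U)$,*
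$$\|\Phi_{s,t}-\mu_{s,t}\|\le C(t-s)^{(\ell+1)\alpha},\qquad\|\Phi_{s,t}-\mathrm{id}-\sigma\,\mathbf x^{(1)}_{s,t}\|\le C(t-s)^{2\alpha},$$
$$\|\nabla\Phi_{s,t}\|+\|(\nabla\Phi_{s,t})^{-1}\|\le C.$$
*Here $\mathbf x^{(1)}$ is the first level, and $C$ depends only on $l$, $\alpha$, $\sigma$ and $(M_i)$.*

**Lemma 2.2.** *A continuous adapted process $X$ with $\int_0^1|b(r,X_r)|\,dr<\infty$ solves (1.1) if and only if $Y_t=\Phi_t^{-1}(X_t)$ satisfies*
$$Y_t=x_0+\int_0^t(\nabla\Phi_r(Y_r))^{-1}\,b(r,\Phi_r(Y_r))\,dr.\tag{2.1}$$

### 2.2 A Smooth Truncation

For $F$ in the chaoses of order at most $n_0$, set
$$|F|_*^2=\sum_{i=0}^{n_0}\|\mathbf D^iF\|^2,$$
where $\mathbf D$ is the Malliavin derivative with respect to $W$ and the norms are Hilbert–Schmidt norms. By hypercontractivity, $\||F|_*\|_r\le C_r\|F\|_2$. Moreover, a family of such variables that is bounded in probability is bounded in $L^2$ [17, Chapter 6]. Hence $\||\mathbf B^w_{s,t}|_*\|_r\le C(t-s)^{|w|\alpha'}$ for every $r<\infty$ and $\alpha'<H$.

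For a sufficiently large integer $j_0$, the process
$$N_t=\sum_{J\subset[0,t]\ \mathrm{dyadic}}\ \sum_w\big(|J|^{-|w|\alpha}\,|\mathbf B^w_J|_*\big)^{2j_0}$$
therefore satisfies $\mathbb EN_1<\infty$. It is adapted and nondecreasing. Fix $K\ge1$ and define
$$\Theta_t=\chi(N_t/K),\qquad\Omega_t=\{N_t\le2K\}.$$
From now on, constants may depend on $K$, $H$, $\alpha$, $d$, $d_1$, $p$, $q$, $\sigma$ and the lift.

An interval with dyadic endpoints is a union of dyadic intervals, with at most two of each length. Chen's relation and continuity thus give
$$|\mathbf B^w_{u,v}|\le C(v-u)^{|w|\alpha}\quad\text{for }u<v\le t,\ \text{on }\{N_t<5K\}.\tag{2.2}$$
In particular, on $\Omega_t$ the bounds of Lemma 2.1 in the variable $x$ hold up to time $t$ with deterministic constants.

### 2.3 Integration by Parts

We realize $\mathbb E_s$ on functionals of $W$ by integrating out the increments after time $s$. The parameter $y$ below may therefore be replaced by any $\mathcal F_s$-measurable vector.

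**Proposition 2.3.** *There is $h_0>0$ with the following property. Let $0<t-s\le h_0$ and $f\in C_c^\infty(\mathbb R^d)$. Let $a(y)$ be either $1$ or an entry of $(\nabla\Phi_t(y))^{-1}$, and put*
$$G(y)=\mathbb E_s\big[\Theta_t\,a(y)f(\Phi_t(y))\big].$$
*Then, for $l=0,1,2$ and $r\in(1,\infty)$,*
$$|\nabla^lG(y)|\le C_r(t-s)^{-lH}\big(\mathbb E_s[\mathbf 1_{\Omega_t}|f(\Phi_t(y))|^r]\big)^{1/r}\le C_r(t-s)^{-lH-Hd/r}\|f\|_{L^r}.\tag{2.3}$$

*Proof.* Write $\varsigma=\varsigma_{s,t}$ and $\varphi=\varsigma^{-1}K_H(t,\cdot)\mathbf 1_{(s,t)}$. Set
$$\gamma=\int\varphi\,dW=\varsigma^{-1}(B_t-\mathbb E_sB_t),\qquad W'=W-\gamma\int_0^\cdot\varphi.$$
The vector $\gamma$ is standard Gaussian and independent of $W'$, and $W'=W$ on $[0,s]$. We freeze $W'$ and regard everything as a function of $\gamma$.

Each $F$ in the chaoses of order at most $n_0$ is a polynomial in $\gamma$, and so is each $\mathbf D^iF$. A derivative in $\gamma$ is a Malliavin derivative in a unit direction. Therefore
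$$|\partial_\gamma^iF|\le|F|_*,\qquad\big|\partial_\gamma^i|F|_*^2\big|\le C_i|F|_*^2.$$
The series defining $N_t$ consists of polynomials of bounded degree and converges for almost every $\gamma$. It thus converges locally uniformly with all derivatives, and $|\partial_\gamma^iN_t|\le C_iN_t$. Hence all $\gamma$-derivatives of $\Theta_t$ are bounded.

The Chen and shuffle identities at dyadic times hold for almost every $\gamma$, hence for all $\gamma$. The argument for (2.2) applies to the $\gamma$-derivatives as well. Lemma 2.1 therefore applies on $U=\{\gamma:N_t<5K\}$.

By adaptedness, $\Phi_s$ does not depend on $\gamma$. Since $\Phi_t=\Phi_{s,t}\circ\Phi_s$ and $\partial_\gamma(B_t-B_s)=\varsigma I$, we obtain on $U$
$$\Gamma:=\varsigma^{-1}\partial_\gamma\Phi_t(y)=\sigma(\Phi_s(y))+O\big((t-s)^{2\alpha-H}\big),$$
and all derivatives of $\Gamma$ in $(y,\gamma)$ are bounded. For small $h_0$ we have $\Gamma\Gamma^T\ge\frac{\lambda_0}2I_d$, and
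$$(\nabla f)(\Phi_t(y))=\varsigma^{-1}(\Gamma\Gamma^T)^{-1}\Gamma\,\nabla_\gamma\big[f(\Phi_t(y))\big].$$
Gaussian integration by parts now removes one derivative from $f$. It costs a factor $C\varsigma^{-1}(1+|\gamma|)$ and does not enlarge the support of the weight. After at most $l$ such steps,
$$|\nabla^lG(y)|\le C\varsigma^{-l}\,\mathbb E_s\big[(1+|\gamma|)^l\,\mathbf 1_{\Omega_t}|f(\Phi_t(y))|\big].$$
Hölder's inequality and (1.2) give the first bound.

For the second, take $0\le f\in C_c^\infty$ and write $f=\partial_1\cdots\partial_dg$ with $\|g\|_\infty\le\|f\|_{L^1}$. Use the weight $\chi(N_t/2K)\ge\mathbf 1_{\Omega_t}$ and integrate by parts $d$ times. This gives
$$\mathbb E_s[\mathbf 1_{\Omega_t}f(\Phi_t(y))]\le C\varsigma^{-d}\|f\|_{L^1}.$$
The inequality extends to nonnegative Borel functions, and we apply it to $|f|^r$. ∎

## 3. Sketch of the Proof

Fix $t_*\in[0,1]$ and let $\tau=t_*\wedge\inf\{t:N_t>K\}$. For a solution $X$, we call $y_t=Y_{t\wedge\tau}$ its *stopped pullback*. Since $\Theta_t=1$ for $t<\tau$, (2.1) gives
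$$|\dot y_t|\le C\,\Theta_t\,|b(t,\Phi_t(y_t))|.\tag{3.1}$$
All three parts of Theorem 1.1 follow from one estimate.

**Proposition 3.1.** *Assume (H1) and (H2). Let $X$ and $\tilde X$ be solutions on the same filtered space, with the same noise and with data $(x_0,b)$ and $(\tilde x_0,\tilde b)$. Suppose that $0<\delta\le1/2$ and*
$$\|b\|_{p,q},\ \|\tilde b\|_{p,q}\le M,\qquad|x_0-\tilde x_0|+\|b-\tilde b\|_{p,q}\le\delta.$$
*Then*
$$\mathbb E\log\Big(1+\frac{|Y_\tau-\tilde Y_\tau|}\delta\Big)\le C|\log\delta|^{1-\frac1{2q}}.\tag{3.2}$$
*If $\kappa>0$, the right-hand side can be replaced by $C$. The constant depends on the data only through $M$, and is independent of $t_*$ and $\delta$.*

Section 4 shows that a stopped pullback typically moves by at most $Ch^H$ in time $h$. It then shows that this is enough for a density bound. Section 5 bounds the growth of the logarithm on each block $[T,2T]$ in terms of the norms of the drifts on that block. Only $O(|\log\delta|)$ blocks matter. Since $q<\infty$, their total contribution is $o(|\log\delta|)$.

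## 4. Bounds for the Drift and the Density

Fix a nonnegative $\beta\in L^q([0,1])$. For an interval $J$, put
$$c(J)=|J|^\kappa\,\|\beta\|_{L^q(J)}.$$
Constants may now also depend on an upper bound for $\|\beta\|_{L^q}$. This section uses (H1) but not (H2).

### 4.1 Increments of the Pullback

For additive noise, estimates of the following kind appear in [2] and [4].

**Lemma 4.1.** *There is $C_0$ such that, if $\|b(t)\|_{L^p}\le\beta(t)$, the stopped pullback of any solution satisfies*
$$\mathbb E_s\int_s^t|\dot y_r|\,dr\le C_0(t-s)^H\,c([s,t]),\qquad0\le s<t\le1.\tag{4.1}$$

*Proof.* Stop $y$ additionally when its variation reaches $n$. Then (3.1) still holds and $A_t=\int_0^t|\dot y|$ is bounded. The constants below do not depend on $n$, so this stopping can be removed by monotone convergence.

Choose $\vartheta<1$ with $\vartheta p>1$ and $\vartheta q'>1$, and put $a=Hd/(\vartheta p)$. By (H1),
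$$(H+a)\vartheta q'=(\vartheta H+Hd/p)\,q'<1.\tag{4.2}$$

Let $0<t-s\le h_0$, $t_k=t-2^{-k}(t-s)$ and $f\in C_c^\infty$. Write $\Theta_tf(\Phi_t(y_t))$ as a telescoping sum along the points $y_{t_k}$. Apply (2.3) with $l=0$ to the first term. Apply it with $l=1$, conditionally on $\mathcal F_{t_{k+1}}$, to the difference between $y_{t_{k+1}}$ and $y_{t_k}$. This gives
$$\big|\mathbb E_s[\Theta_tf(\Phi_t(y_t))]\big|\le R_t\|f\|_{L^{\vartheta p}},\qquad R_t=C(t-s)^{-a}+C\,\mathbb E_s\int_s^t(t-u)^{-H-a}\,dA_u.$$
Since $H+a<1$, $R_t$ is almost surely finite for almost every $t$. For such $t$ the bound extends to Borel $f$. Taking $f=|b(t,\cdot)|^{1/\vartheta}$ and using (3.1) and Jensen's inequality, we get
$$\mathbb E_s|\dot y_t|\le C\beta(t)R_t^\vartheta.$$

For $h\le h_0$, set $Z=h^{-H}\mathbb E_s(A_{s+h}-A_s)$. Minkowski's inequality and (4.2) yield
$$\|R\|_{L^{\vartheta q'}([s,s+h])}\le Ch^{\frac1{\vartheta q'}-a}(1+Z).$$
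Since $1/q'-Hd/p=H+\kappa$, Hölder's inequality gives
$$Z\le C\,c([s,s+h])\,(1+Z)^\vartheta.$$
As $Z<\infty$ and $\vartheta<1$, this first shows $Z\le C$ and then (4.1). Longer intervals are handled by subdivision. ∎

Let $\mathcal A$ be the class of adapted absolutely continuous processes with deterministic initial value that satisfy (4.1). It is convex and closed under stopping.

For $y\in\mathcal A$, put $A_{s,t}=\int_s^t|\dot y|$. For $r>0$ we have the identity $A_{s,t}^{r+1}=(r+1)\int_s^tA_{u,t}\,d_u(A_{s,u}^r)$. Conditioning the integrand on $\mathcal F_u$ gives
$$\mathbb E_sA_{s,t}^{r+1}\le(r+1)\,C_0(t-s)^Hc([s,t])\;\mathbb E_sA_{s,t}^r.\tag{4.3}$$
In particular, $(\mathbb E_sA_{s,t}^r)^{1/r}\le C_r(t-s)^Hc([s,t])$ for every $r\ge1$.

### 4.2 Density Estimate

**Proposition 4.2.** *There is a deterministic function $\Lambda:(0,1]\to[1,\infty]$ such that, for all $y\in\mathcal A$ and Borel $f\ge0$,*
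$$\mathbb E[\mathbf 1_{\Omega_t}f(\Phi_t(y_t))]\le C\Lambda(t)\,t^{-Hd}\|f\|_{L^1},\tag{4.4}$$
*and*
$$\frac1T\int_T^{2T}\Lambda(t)^r\,dt\le C_r\qquad\text{for all }r<\infty,\ 0<T\le\tfrac12.\tag{4.5}$$

*Proof.* Fix $t$, and put $\eta_k=2^{-k}t$ and $t_k=t-\eta_k$. Define
$$v_k=\Phi_{t_k}(y_{t_k}),\qquad\xi_k=v_k+\sigma(v_k)(B_t-B_{t_k}).$$
Let $D_k$ be the best constant in $\mathbb E[\mathbf 1_{\Omega_{t_k}}f(\xi_k)]\le D_k\|f\|_{L^1}$. Then $D_0\le Ct^{-Hd}$. We claim that
$$D_{k+1}\le(1+C\varepsilon_k)D_k+C\eta_k,\qquad\varepsilon_k=\eta_k^{2\alpha-H}+c([t_k,t_{k+1}]).\tag{4.6}$$

Given $\mathcal F_{t_{k+1}}$, the vectors $\xi_k$ and $\xi_{k+1}$ are Gaussian. Their covariances are $\varsigma^2\sigma\sigma^T(v_k)$ and $\varsigma^2\sigma\sigma^T(v_{k+1})$, where $\varsigma=\varsigma_{t_{k+1},t}\asymp\eta_k^H$. With $\pi=\mathbb E_{t_{k+1}}B_t-B_{t_{k+1}}$, their means $m$ and $m'$ satisfy
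$$m'-m=v_{k+1}-v_k-\sigma(v_k)(B_{t_{k+1}}-B_{t_k})+\big(\sigma(v_{k+1})-\sigma(v_k)\big)\pi.$$

The vector $\pi$ is centred Gaussian with variance $O(\eta_k^{2H})$. Hence $\mathbb P(|\pi|>\eta_k^\alpha)\le C\eta_k^{Hd+1}$. This event contributes at most $C\eta_k\|f\|_{L^1}$ to $\mathbb Ef(\xi_{k+1})$.

On $\Omega'=\Omega_{t_{k+1}}\cap\{|\pi|\le\eta_k^\alpha\}$, Lemma 2.1 gives
$$\eta_k^{-H}|m'-m|+|\sigma(v_{k+1})-\sigma(v_k)|\le C\Delta,\qquad\Delta:=\eta_k^{2\alpha-H}+\eta_k^{-H}|y_{t_{k+1}}-y_{t_k}|.$$
Let $\mathsf k(x)=\eta_k^{-Hd}(1+\eta_k^{-H}|x|)^{-d-1}$. Then $\|\mathsf k\|_{L^1}\le C$ and
$$\mathsf k(x+x')\le(1+\eta_k^{-H}|x'|)^{d+1}\,\mathsf k(x).\tag{4.7}$$
Interpolate the means and covariances linearly. By the mean value theorem and (4.7), on $\Omega'$ the two conditional densities differ at $x$ by at most
$$C\Delta(1+\Delta)^{d+1}\,\mathsf k(x-m).$$

Put $\bar m=\mathbb E_{t_k}\xi_k$. Given $\mathcal F_{t_k}$, both $m-\bar m$ and $\xi_k-\bar m$ are centred Gaussian with variance $O(\eta_k^{2H})$. By (4.3), every conditional $L^r$ norm of $\Delta$ is at most $C_r\varepsilon_k$, and $\varepsilon_k\le C$. Hölder's inequality and two applications of (4.7) therefore give
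$$\mathbb E_{t_k}\big[\mathbf 1_{\Omega'}(f(\xi_{k+1})-f(\xi_k))\big]\le C\varepsilon_k\mathbf 1_{\Omega_{t_k}}(f*\mathsf k)(\bar m)\le C\varepsilon_k\mathbf 1_{\Omega_{t_k}}\mathbb E_{t_k}(f*\mathsf k)(\xi_k).$$
The last expression has expectation at most $C\varepsilon_kD_k\|f\|_{L^1}$. Since $\Omega'\subset\Omega_{t_k}$, this proves (4.6).

We have $\xi_k\to\Phi_t(y_t)$ and $\Omega_t\subset\Omega_{t_k}$. Iterating (4.6) thus proves (4.4) for continuous $f$, and hence for Borel $f$, with
$$\Lambda(t)=\exp\Big(C\sum_{k\ge0}\|\beta\|_{L^q([t_k,t_{k+1}])}\Big).$$

It remains to prove (4.5). Let $\mathcal M$ be the Hardy–Littlewood maximal function of $\beta^q$. For any $n\ge1$, bound the first $n$ terms by Hölder's inequality and the others by $\mathcal M$:
$$\sum_k\|\beta\|_{L^q([t_k,t_{k+1}])}\le n^{1/q'}\|\beta\|_{L^q}+C\big(2^{-n}t\mathcal M(t)\big)^{1/q}.$$
Take $n=\lceil\log_2(2+t\mathcal M(t))\rceil$. Since $1/q'<1$, we get $\Lambda(t)^r\le C_r(2+t\mathcal M(t))^{1/2}$. By the weak $(1,1)$ inequality, the set $\{t\in[T,2T]:t\mathcal M(t)>u\}$ has measure at most $CT/u$. This proves (4.5). ∎

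**Corollary 4.3.** *Let $y\in\mathcal A$, let $f$ be Borel, and let $J\subset[T,2T]$ be an interval of length $2^{-k}T$. For every $\varepsilon>0$,*
$$\int_J\big\|\mathbf 1_{\Omega_t}f(t,\Phi_t(y_t))\big\|_p\,dt\le C_\varepsilon|J|^{H+\kappa}\,2^{-k(Hd/p-\varepsilon)}\,\|\mathbf 1_Jf\|_{p,q}.\tag{4.8}$$
*Moreover,*
$$\mathbb E\int_0^1\mathbf 1_{\Omega_t}|f(t,\Phi_t(y_t))|\,dt\le C\|f\|_{p,q}.\tag{4.9}$$

*Proof.* By (4.4) and Hölder's inequality, the left side of (4.8) is at most
$$C\,T^{-Hd/p}\,|J|^{1/q'}\,\|\mathbf 1_Jf\|_{p,q}\Big(\frac1{|J|}\int_J\Lambda^{r/p}\Big)^{1/r}$$
for any $r\ge q'$. By (4.5), the last factor is at most $C_r2^{k/r}$. Taking $r$ large gives (4.8). For (4.9), take $k=0$ and sum over $T=2^{-i}$, $i\ge1$. ∎

## 5. The Logarithmic Estimate

We work in the setting of Proposition 3.1. Let $y$ and $\tilde y$ be the stopped pullbacks, and put $z=y-\tilde y$. Choose $\bar b\in C_c^\infty([0,1]\times\mathbb R^d;\mathbb R^d)$ with $\|\bar b-b\|_{p,q}\le\delta$, and apply Section 4 with
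$$\beta(t)=\|b(t)\|_{L^p}+\|\tilde b(t)\|_{L^p}+\|\bar b(t)\|_{L^p}.$$
Thus $y,\tilde y\in\mathcal A$. Define the bounded random field
$$F_t(x)=\Theta_t(\nabla\Phi_t(x))^{-1}\,\bar b(t,\Phi_t(x)).$$
Fix a block $I=[T,2T]$ with $0<T\le1/2$. By (2.1), and by (4.8) with $k=0$ applied to $b-\bar b$ and $\tilde b-\bar b$,
$$\dot z_t=\mathbf 1_{\{t<\tau\}}\big(F_t(y_t)-F_t(\tilde y_t)\big)+\rho_t,\qquad\mathbb E\int_I|\rho_t|\,dt\le C\delta T^H.\tag{5.1}$$

### 5.1 Square Bounds at a Fixed Scale

Let $\mathbb D_k$ be the partition of $I$ into $2^k$ equal intervals. Fix $k_0$ with $2^{-k_0}\le h_0$. For $J\in\mathbb D_k$ with $k\ge k_0$, put
$$s_J=\inf J-|J|,\qquad G_J(x)=\mathbb E_{s_J}\int_JF_t(x)\,dt.$$
For $t\in J$ we have $|J|\le t-s_J\le2|J|\le h_0$.

**Lemma 5.1.** *There are $\varepsilon_0>0$ and numbers $m_J$ such that, for all $k\ge k_0$,*
$$\Big(\sum_{J\in\mathbb D_k}m_J^2\Big)^{1/2}\le C2^{-\varepsilon_0k}c(I),$$
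*and, for all $J\in\mathbb D_k$ and $\bar y\in\mathcal A$,*
$$\|\nabla G_J(\bar y_{s_J})\|_2+|J|^H\|\nabla^2G_J(\bar y_{s_J})\|_2+|J|^{-H}\Big\|\int_J(|\dot y|+|\dot{\tilde y}|)\Big\|_2\le m_J.$$

*Proof.* Let $\Xi$ be any of the four variables
$$|\nabla G_J(\bar y_{s_J})|,\qquad|J|^H|\nabla^2G_J(\bar y_{s_J})|,\qquad|J|^{-H}\int_J|\dot y|,\qquad|J|^{-H}\int_J|\dot{\tilde y}|.$$
We have
$$\|\Xi\|_p\le C_\varepsilon\,c(J)\,2^{-k(Hd/p-\varepsilon)}.\tag{5.2}$$
For the first two variables, use the first inequality of (2.3) with $r=p$, and then (4.8) for $\bar y$ stopped at $s_J$. For the other two, use (3.1) and (4.8).

If $p<2$, we also have
$$\mathbb E\,\Xi^2\le C\,c(J)^{2-p}\,\mathbb E\,\Xi^p.\tag{5.3}$$
Indeed, the first two variables are bounded by $Cc(J)$, by the second inequality of (2.3). For the other two, combine (4.3) for $r=p$ with $\mathbb E\,\Xi^2\le(\mathbb E\,\Xi^p)^{p-1}(\mathbb E\,\Xi^{p+1})^{2-p}$.

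In all cases we may therefore take $m_J=C_\varepsilon\,c(J)\,2^{-k(Hd/\max(p,2)-\varepsilon)}$. Furthermore,
$$\Big(\sum_{J\in\mathbb D_k}c(J)^2\Big)^{1/2}\le2^{-k\kappa+k(\frac12-\frac1q)_+}\,c(I).$$
It remains to check that
$$\kappa+\frac{Hd}{\max(p,2)}-\Big(\frac12-\frac1q\Big)_+>0.$$
This is clear for $q\le2$. For $q>2$, the expression equals $\frac12-H-Hd(\frac1p-\frac12)_+$, which is positive by (H2). ∎

### 5.2 The Estimate on One Block

For $x,a\in\mathbb R^d$, set
$$\langle x\rangle=(\delta^2+|x|^2)^{1/2},\qquad\Psi(x,a)=\log\Big(1+\frac{|x-a|^2}{\langle a\rangle^2}\Big),$$
$$P(x,a)=\nabla_x\Psi(x,a)\otimes x=\frac{2(x-a)\otimes x}{\langle a\rangle^2+|x-a|^2}.$$
We have $|\nabla_x\Psi|\le1/\delta$. The denominator of $P$ is at least $\langle x\rangle^2/2$, so $|P|\le C$ and $|\nabla_xP|\le C/\langle x\rangle$. It follows that
$$|P(x,a)-P(x',a)|^2\le C\Psi(x,x'),\qquad|P(x,a)|^2\le C\Psi(x,a).\tag{5.4}$$
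For the first inequality, use the mean value theorem if $|x-x'|\le\langle x'\rangle/2$, and the boundedness of $P$ otherwise. The second is the case $x'=a$.

**Lemma 5.2.** *We have $\mathbb E\,\Psi(z_{2T},z_T)\le C\big(c(I)+T^H\big)$.*

*Proof.* We estimate all the dyadic sums at once. Put
$$Q_k=\mathbb E\sum_{[s,t]\in\mathbb D_k}\Psi(z_t,z_s),\qquad Q=\sup_{k\ge0}Q_k.$$
Since $\Psi(x,a)\le|x-a|/\delta$, Lemma 4.1 shows that $Q<\infty$.

*Step 1: Riemann sums.* Fix $j\ge0$. For $t\in[T,2T)$, let $[t]$ be the last grid point of $\mathbb D_j$ not exceeding $t$. Define
$$g_t=\mathbf 1_{\{t<\tau\}}\nabla_x\Psi(z_t,z_{[t]}),\qquad P_t=g_t\otimes z_t,$$
and set both to zero for $t<T$. They vanish at the grid points of $\mathbb D_j$. The chain rule and (5.1) give
$$Q_j\le S+CT^H,\qquad S=\mathbb E\int_Ig_t\cdot\big(F_t(y_t)-F_t(\tilde y_t)\big)\,dt.$$
The process $g$ is bounded and has finitely many discontinuities. The field $F$ is bounded and continuous in space. By dominated convergence, $S=\lim_kS_k$, where
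$$S_k=\mathbb E\sum_{J\in\mathbb D_k}g_{s_J}\cdot\int_J\big(F_t(y_{s_J})-F_t(\tilde y_{s_J})\big)\,dt.$$

Let $y^\lambda=\lambda y+(1-\lambda)\tilde y\in\mathcal A$. For any $v\le s_J$, conditioning on $\mathcal F_{s_J}$ gives
$$\mathbb E\Big[g_v\cdot\int_J\big(F_t(y_v)-F_t(\tilde y_v)\big)\,dt\Big]=\int_0^1\mathbb E\big[\nabla G_J(y^\lambda_v):P_v\big]\,d\lambda.\tag{5.5}$$
In particular, Lemma 5.1 yields $|S_{k_0}|\le Cc(I)$.

*Step 2: Increments of $P$.* Let $k>k_0$ and $J\in\mathbb D_k$, and let $J'\in\mathbb D_{k-1}$ be the parent of $J$. Write $s=s_J$ and $u=s_{J'}$. If $u<T$, then $s\le T$ and $P_u=P_s=0$. Otherwise $[u,s]$ is either the interval of $\mathbb D_{k-1}$ preceding $J'$ or the left half of that interval. We claim that
$$\sum_{J\in\mathbb D_k}\mathbb E|P_s-P_u|^2\le C(1+Q).\tag{5.6}$$

For $k\le j$ all terms vanish, so let $k>j$. Terms with $\tau\le u$ vanish. At most two terms have $u<\tau\le s$, and these are bounded.

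Now suppose $s<\tau$. If $[u]=[s]$, then (5.4) bounds the term by $C\Psi(z_s,z_u)$. If $[u]\ne[s]$, then $s$ is the right endpoint of the interval of $\mathbb D_j$ starting at $[u]$. In this case $P_s=0$, and (5.4) gives
$$|P_u|^2\le C\Psi(z_s,z_u)+C\Psi(z_s,z_{[u]}).$$
Each interval of $\mathbb D_j$ occurs at most once in this way. The sum in (5.6) is therefore at most $C(1+Q_k+Q_{k-1}+Q_j)$.

*Step 3: Telescoping.* Apply (5.5) with $v=s$ and with $v=u$. This gives
$$S_k-S_{k-1}=\sum_{J\in\mathbb D_k}\int_0^1\mathbb E\Big[\nabla G_J(y^\lambda_s):(P_s-P_u)+\big(\nabla G_J(y^\lambda_s)-\nabla G_J(y^\lambda_u)\big):P_u\Big]d\lambda.$$
By the Cauchy–Schwarz inequality, Lemma 5.1 and (5.6), the first terms contribute at most $C(\sum_Jm_J^2)^{1/2}\sqrt{1+Q}$.

The second term vanishes if $u<T$. Otherwise it is bounded by
$$C\,|y^\lambda_s-y^\lambda_u|\int_0^1\big|\nabla^2G_J\big(\nu y^\lambda_s+(1-\nu)y^\lambda_u\big)\big|\,d\nu.$$
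The argument of $\nabla^2G_J$ is the value at time $s$ of the process $\nu y^\lambda+(1-\nu)y^\lambda_{\cdot\wedge u}$, which belongs to $\mathcal A$. Also, $[u,s]$ consists of one or two intervals of $\mathbb D_k$, and each of these is used at most twice. By Lemma 5.1, the second terms contribute at most $C\sum_Jm_J^2$.

Since $c(I)\le C$, we obtain
$$|S_k-S_{k-1}|\le C2^{-\varepsilon_0k}\,c(I)\sqrt{1+Q}.$$
Summing over $k$ and taking the supremum over $j$ yields
$$Q\le C\,c(I)\sqrt{1+Q}+CT^H.$$
As $Q$ is finite, this gives first $Q\le C$ and then $Q_0\le Q\le C(c(I)+T^H)$. ∎

*Proof of Proposition 3.1.* For $x\ge0$ we have $\log(1+x)\le\sqrt{2\log(1+x^2)}+\log(1+x^2)$. Since $\langle\cdot\rangle$ is $1$-Lipschitz, Lemma 5.2 gives
$$\mathbb E\log\frac{\langle z_{2T}\rangle}{\langle z_T\rangle}\le C\big(c(I)^{1/2}+T^{H/2}\big).$$
Let $n=\lceil H^{-1}\log_2(1/\delta)\rceil$. By Lemma 4.1, $\mathbb E|z_{2^{-n}}|\le C\delta$. Summing over the blocks $I_i=[2^{-i},2^{1-i}]$ for $1\le i\le n$, we find
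$$\mathbb E\log\frac{\langle z_1\rangle}\delta\le C+C\sum_{i=1}^n2^{-i\kappa/2}\,\|\beta\|_{L^q(I_i)}^{1/2}.$$
By Hölder's inequality, the sum is at most $n^{1-\frac1{2q}}\|\beta\|_{L^q}^{1/2}$. It is bounded independently of $n$ if $\kappa>0$. Since $z_1=Y_\tau-\tilde Y_\tau$, the proposition follows. ∎

## 6. Proof of the Main Result

*Uniqueness.* Let $X$ and $\tilde X$ have the same data. Then (3.2) holds for every $\delta\in(0,1/2]$. Divide by $|\log\delta|$ and let $\delta\downarrow0$. Fatou's lemma gives $Y_\tau=\tilde Y_\tau$ almost surely. We have $\tau=t_*$ on $\{N_1\le K\}$, and $N_1<\infty$ almost surely. Letting $K\to\infty$, varying $t_*$ and using continuity proves part 2.

*Convergence.* Suppose that $(x_n,b_n)\to(x_0,b)$, and let $X^n$ be corresponding solutions. By (3.2) and Markov's inequality, $Y^n_{t\wedge\tau}$ is Cauchy in probability for each $t$. By (4.3),
$$\mathbb E|Y^n_{t\wedge\tau}-Y^n_{s\wedge\tau}|^r\le C_r|t-s|^{rH}\qquad\text{for all }r\ge1,$$
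uniformly in $n$. Kolmogorov's criterion gives equicontinuity in probability, so the stopped processes are Cauchy in probability for the uniform norm. Take $t_*=1$ and let $K\to\infty$. Then $Y^n$ converges uniformly in probability to a continuous process $Y$. Consequently $X^n$ converges in the same sense to $X_t:=\Phi_t(Y_t)$.

*Existence.* Take $x_n=x_0$ and $b_n\in C_c^\infty$ with $b_n\to b$. For each $n$ and almost every $\omega$, (2.1) is an ordinary differential equation with a bounded Lipschitz coefficient. Picard iteration gives a solution adapted to the completed filtration of $B$. The limit $X$ is adapted to the same filtration.

By (4.9), uniformly in $n$,
$$\mathbb E\int_0^\tau|f(t,X^n_t)|\,dt\le C\|f\|_{p,q}.$$
This bound passes to $X$ for $f\in C_c$, and hence for all Borel $f$. For any $m$, we deduce that
$$\mathbb E\int_0^\tau|b_n(t,X^n_t)-b(t,X_t)|\,dt\le C\|b_n-b_m\|_{p,q}+C\|b_m-b\|_{p,q}+\mathbb E\int_0^1|b_m(t,X^n_t)-b_m(t,X_t)|\,dt.$$
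Letting $n\to\infty$ and then $m\to\infty$ shows that the left side tends to zero. Moreover, $(\nabla\Phi_t)^{-1}$ is bounded and Lipschitz before $\tau$. We may therefore pass to the limit in (2.1) on $[0,\tau]$. Letting $K\to\infty$ and applying Lemma 2.2 proves part 1.

*Stability.* Apply the convergence statement to the sequence that alternates $(x_n,b_n)$ with $(x_0,b)$. Its limit must be $X$, which proves part 3. ∎

## Appendix A. Technical Lemmas

*Proof of Lemma 2.1.* We run the induction of Davie [10] and Bailleul [1] in the norm $\|\cdot\|_{C^l}$ in the variables $(x,z)$. Compositions are taken in $x$ at fixed $z$. Put $\theta=(\ell+1)\alpha>1$. For $s<u<t$ and every $l$,
$$\|\mu_{s,t}-\mathrm{id}\|_{C^l}\le C(t-s)^\alpha,\qquad\|\mu_{u,t}\circ\mu_{s,u}-\mu_{s,t}\|_{C^l}\le C(t-s)^\theta.\tag{A.1}$$
The first bound is immediate. For the second, expand $\mu_{u,t}\circ\mu_{s,u}$ by Taylor's formula. By the shuffle and Chen identities, the terms of total word length at most $\ell$ add up to $\mu_{s,t}$. What remains is a finite sum of monomials in $\mathbf x_{s,u}$ and $\mathbf x_{u,t}$ of total word length at least $\ell+1$. Their coefficients are smooth functions of $(x,\mathbf x_{s,u})$ with bounded derivatives. This identity holds for all $z\in U$, so it can be differentiated.

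Let $\mu^n_{s,t}$ be the composition of the Euler maps along $2^n$ equal steps. Suppose that
$$\|\mu^n_{s,t}-\mu_{s,t}\|_{C^l}\le C_1(t-s)^\theta\quad\text{whenever }t-s\le h,\tag{A.2}$$
where $C_1h^{\theta-\alpha}\le1$. This is trivial for $n=0$. With $u=(s+t)/2$,
$$\mu^{n+1}_{s,t}-\mu_{s,t}=(\mu^n_{u,t}-\mu_{u,t})\circ\mu^n_{s,u}+(\mu_{u,t}\circ\mu^n_{s,u}-\mu_{u,t}\circ\mu_{s,u})+(\mu_{u,t}\circ\mu_{s,u}-\mu_{s,t}).$$
By the chain rule and (A.1), used up to order $l+1$, each of the first two terms has norm at most $(1+Ch^\alpha)C_12^{-\theta}(t-s)^\theta$. The total is therefore at most
$$\big[(1+Ch^\alpha)2^{1-\theta}C_1+C\big](t-s)^\theta.$$
Choosing $C_1$ large and then $h$ small proves (A.2) for all $n$.

The step-$\ell$ Euler scheme converges pointwise to the flow [12, Section 10.3]. Since $l$ is arbitrary, the flow is smooth and inherits (A.2). For short intervals, this gives the first two bounds of the lemma and $|\nabla\Phi_{s,t}-I|\le1/2$. The remaining assertions follow on such intervals, and extend to all intervals by the flow property. ∎

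*Proof of Lemma 2.2.* We argue pathwise. By Lemma 2.1, we may replace $\mu_{s,t}$ by $\Phi_{s,t}$ in Definition 1.5. Write $b_r=b(r,X_r)$. If (2.1) holds, then
$$X_t-\Phi_{s,t}(X_s)=\Phi_t(Y_t)-\Phi_t(Y_s)=\int_s^t\nabla\Phi_{r,t}(X_r)\,b_r\,dr=\int_s^tb_r\,dr+O\Big((t-s)^\alpha\int_s^t|b_r|\,dr\Big).$$
The error is bounded by a control raised to the power $1+\alpha$.

Conversely, let $X$ be a solution. Then $Y_t-Y_s=\Phi_t^{-1}(X_t)-\Phi_t^{-1}(\Phi_{s,t}(X_s))$. Hence, for some control $\varpi$ and some $\theta>1$,
$$Y_t-Y_s=\big((\nabla\Phi_s(Y_s))^{-1}+o(1)\big)\int_s^tb_r\,dr+O\big(\varpi(s,t)^\theta\big),$$
uniformly as $t-s\to0$. Summing along partitions with vanishing mesh gives (2.1). ∎

## Appendix B. Proof of Proposition 1.2

We transmit a sign through a sequence of shear flows accumulating at time zero. The mechanism is that of Tsirelson's example [24]. Hess-Childs and Rowan [16] used random alternating shears to disprove pathwise uniqueness for drifts in Hölder classes.

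*The drift.* Since $\kappa<0$, we can choose $\lambda\in(0,1)$ and $\nu\in(\lambda H,H)$ with
$$\omega:=\nu-1+\frac{\lambda Hd}p+\frac1q>0.$$
Put $\Delta_k=2^{-k^2}$, $s_k=\Delta_k^\lambda$, $R_k=\Delta_k^\nu$ and $J_k=[s_k,s_k+\Delta_k]$. We use only large $k$, so that
$$J_k\subset[0,1],\qquad J_{k+1}\subset[0,s_k/2],\qquad3R_{k+1}\le k^{-2}R_k.$$
Let $e_k$ alternate between the first two coordinate vectors. Choose smooth functions $\psi_k:\mathbb R\to[-1,1]$ with $\psi_k(u)=\operatorname{sgn}\sin(\pi u/2)$ whenever $\operatorname{dist}(u,2\mathbb Z)\ge k^{-2}$. Define
$$b(t,x)=\frac{R_k}{\Delta_k}\,\chi\Big(\frac{|x|}{ks_k^H}\Big)\,\psi_k\Big(\frac{x\cdot e_{k+1}}{R_{k+1}}\Big)\,e_k\qquad\text{for }t\in J_k,$$
and $b=0$ at all other times. The $k$th piece has norm at most $Ck^{d/p}\Delta_k^\omega$, so $b\in L^q_tL^p_x$.

*A good event.* Suppose that $X=\mathsf S(B)$ is a strong solution starting from $0$. Let $E_k$ be the event that
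$$|X_{s_k}|\le\tfrac12ks_k^H,\qquad\sup_{t\in J_k}|B_t-B_{s_k}|\le k^{-2}R_{k+1},\qquad\operatorname{dist}\Big(\frac{X_{s_k}\cdot e_{k+1}}{R_{k+1}},\,2\mathbb Z\Big)\ge3k^{-2}.$$
The first condition fails with summable probability, because $|X_{s_k}-B_{s_k}|\le\sum_{i>k}R_i\le s_k^H$. So does the second, because $\nu<H$.

For the third, note that $b$ vanishes on $(s_k/2,s_k)$. Given $\mathcal F_{s_k/2}$, the variable $X_{s_k}\cdot e_{k+1}$ is therefore Gaussian, with standard deviation of order $s_k^H\ge R_{k+1}$. The failure probability is $O(k^{-2})$. Hence $E=\bigcap_{k\ge k_1}E_k$ has probability at least $1/2$ for some large $k_1$.

*A small perturbation.* For $n>k_1$, let $h^n$ vanish on $[0,s_n/2]$, equal $2R_{n+1}e_{n+1}$ on $[s_n,1]$, and be linear in between. The Cameron–Martin norm of an absolutely continuous path $h$ starting at $0$ is at most $C\|\dot h\|_{L^{1/(1-H)}}$; see the proof of [15, Lemma 4.2]. For $h^n$, this bound is $CR_{n+1}s_n^{-H}$, which tends to zero.

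The laws of $B+h^n$ and $B$ are thus equivalent, and their total variation distance tends to zero. By Lusin's theorem,
$$X^n:=\mathsf S(B+h^n)\longrightarrow X\quad\text{in probability}.\tag{B.1}$$
The process $X^n$ solves the equation driven by $B+h^n$. By adaptedness, it agrees with $X$ up to time $s_n/2$. Hence $X^n_{s_n}-X_{s_n}=2R_{n+1}e_{n+1}$.

*Amplification.* Work on $E$. Suppose that, for some $k_1\le k\le n$ and one choice of sign,
$$|X^n_{s_k}-X_{s_k}\pm2R_{k+1}e_{k+1}|\le3R_{k+2}.\tag{B.2}$$
This holds for $k=n$. During $J_k$, both paths remain in the region where the cutoff equals $1$. Their $e_{k+1}$-coordinates move only through the common noise. By the definition of $E_k$, the factor $\psi_k$ is constantly $1$ along one path and constantly $-1$ along the other. Their difference therefore changes by exactly $\pm2R_ke_k$ during $J_k$.

Since $2R_{k+1}+3R_{k+2}\le3R_{k+1}$, at the end of $J_k$ the difference is within $3R_{k+1}$ of $\pm2R_ke_k$. It stays constant until $s_{k-1}$, so (B.2) holds for $k-1$.

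By induction, on $E$ we have $|X^n_t-X_t|\ge R_{k_1}$ at time $t=s_{k_1}+\Delta_{k_1}$, for every $n>k_1$. This contradicts (B.1). ∎
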